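\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\allowdisplaybreaks
\title[Continuous bundles of injective factors]{Continuous bundles of injective factors and the flow of weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{46L10; 46L36; 46L55}
\keywords{Continuous bundles of von Neumann algebras, injective factors, flow of weights}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\IC}{{\mathbb C}}
\newcommand{\IM}{{\mathbb M}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IT}{{\mathbb T}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cZ}{{\mathcal Z}}
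\newcommand{\ru}{{\mathrm u}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\begin{abstract}
We introduce continuous $\mathrm{W}^*$-bundles whose fibers need not be tracial, and
extend the Connes--Krieger--Haagerup classification to them. Over a finite-dimensional
compact metrizable space, the bundles of injective type $\mathrm{III}$ factors are
classified by their flows of weights, and every upper semi-continuous bundle of
conservative ergodic flows occurs. In particular, all bundles of injective type
$\mathrm{III}_1$ factors over such a space are trivial. Over an arbitrary compact
metrizable space, the same holds for the bundles with property $\Gamma$, which we
characterize by means of the modular group.
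\end{abstract}
\maketitle

\section{Introduction}
Continuous bundles of tracial von Neumann algebras were introduced by Ozawa (\cite{ozawa}).
He proved that a separable bundle of hyperfinite $\mathrm{II}_1$ factors $\cR$ over a
finite-dimensional space is trivial, which is the uniqueness of $\cR$ for continuous families.
The remaining part of the classification of injective factors is of a different nature.
By the theorems of Connes, Krieger, and Haagerup (\cite{connes,krieger,haagerup}), there are
as many injective factors of type $\mathrm{III}$ as there are conservative ergodic flows, and
the isomorphism class can change from point to point in a natural family, such as a family of KMS states.
In this paper, we classify such families. Neither local triviality nor
constancy of the fiber is assumed.

Throughout, $K$ is a compact metrizable space and all fibers have separable preduals.
For $\lambda\in K$, let $M_\lambda$ be a von Neumann algebra with a faithful normal state $\p_\lambda$,
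and let $\xi_\lambda$ be the positive vector of the standard bimodule $L^2(M_\lambda)$ which
represents $\p_\lambda$. Operations on sections are performed pointwise, and we write
$\|\eta\|_\lambda=\|\eta_\lambda\|$ and $\|\eta\|_{\ru}=\sup_\lambda\|\eta_\lambda\|$.
A $\mathrm{C}^*$-algebra $M$ with $C(K)\subset M\subset\prod M_\lambda$ is said to be
a \emph{continuous $\mathrm{W}^*$-bundle} over $K$ if
\begin{enumerate}[$(1)$]
\item the image of $M$ in $M_\lambda$ is ultraweakly dense for every $\lambda$,
\item $\lambda\mapsto\langle x_\lambda\xi_\lambda y_\lambda,\xi_\lambda\rangle$ is continuous for every $x,y\in M$,
\item the closed unit ball of $M$ is complete for the norm $\|x\xi\|_{\ru}+\|x^*\xi\|_{\ru}$.
\end{enumerate}
For tracial $\p_\lambda$, these are the bundles of \cite{ozawa}.
We denote by $L^2(M)$ the $\|\cdot\|_{\ru}$-closure of $M\xi$, and \emph{we always assume it is separable}.
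An isomorphism $\alpha$ of von Neumann algebras has a canonical unitary implementation $U_\alpha$
between the standard forms. An \emph{isomorphism} of bundles $M$ and $N$ is a family of isomorphisms
$\alpha_\lambda\colon M_\lambda\to N_\lambda$ such that $(U_{\alpha_\lambda})_\lambda$ maps $L^2(M)$
onto $L^2(N)$. It then maps $M$ onto $N$ (Lemma~\ref{lem:basic}), but it need not preserve the states.
The \emph{trivial} bundle $C_\sigma(K,P)$ consists of the bounded strong$^*$-continuous
functions from $K$ into $P$, with a constant state.

We recall the flow of weights (\cite{ct}) of a von Neumann algebra $P$. It is the restriction of the
dual action $\theta$ to the center of the core $\widetilde{P}=P\rtimes_\sigma\IR$.
We work with the space $F(P)$ of the self-adjoint normal functionals on $\cZ(\widetilde{P})$,
and put $T_sf=f\circ\theta_s$. Haagerup and St{\o}rmer (\cite{hs}) associate
$\hat\omega\in F(P)_+$ with each $\omega\in P_*^+$; see Section~\ref{sec:class}.
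We write $\omega_\eta=\langle\,\cdot\,\eta,\eta\rangle$ for $\eta\in L^2(P)$.

Suppose now that an ergodic flow on an abelian von Neumann algebra is given for each $\lambda\in K$,
and let $F_\lambda$ be the self-adjoint part of its predual. A \emph{bundle of flows} is
a separable real Banach space $(\cF,\|\cdot\|_{\ru})$ of sections $f=(f_\lambda)_\lambda$,
$f_\lambda\in F_\lambda$, such that
\begin{enumerate}[$(\rm a)$]
\item $\cF$ is a module over $C(K,\IR)$ and has dense image in every $F_\lambda$,
\item $(T_s)_{s\in\IR}$ leaves $\cF$ invariant and is strongly continuous on it,
\item $\lambda\mapsto f_\lambda(1)$ is continuous and $\lambda\mapsto\|f_\lambda\|$ is upper semi-continuous.
\end{enumerate}
It is \emph{conservative} if none of the flows is conjugate to the translation flow on $\IR$.
An isomorphism from $\cF$ onto $\cF'$ is a family of maps $\gamma_\lambda\colon F_\lambda\to F'_\lambda$,
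induced by conjugacies of flows, which carries $\cF$ onto $\cF'$.
If the fibers of $M$ are factors, then the closed $C(K,\IR)$-module $\cF(M)$
generated by the sections $\hat\omega_\eta$, $\eta\in L^2(M)$, is a bundle of flows (Lemma~\ref{lem:flow}).

\begin{thm}\label{thm:main}
Let $K$ have finite covering dimension. Then $M\mapsto\cF(M)$ induces a bijection from
the isomorphism classes of continuous $\mathrm{W}^*$-bundles over $K$ whose fibers are injective
factors of type $\mathrm{III}$ onto the isomorphism classes of conservative bundles of flows over $K$.
Moreover, for such bundles $M$ and $N$, every isomorphism from $\cF(M)$ onto $\cF(N)$ is induced by
an isomorphism from $M$ onto $N$.
\end{thm}

The injective type $\mathrm{III}_1$ factor $\cR_\infty$ has trivial flow of weights, and so
Haagerup's uniqueness theorem holds for families.

\begin{cor}\label{cor:one}
Let $K$ have finite covering dimension. Then every continuous $\mathrm{W}^*$-bundle over $K$ whose
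fibers are isomorphic to $\cR_\infty$ is trivial.

In particular, let $A$ be a separable unital nuclear $\mathrm{C}^*$-algebra with a flow,
and $(\p_\lambda)_{\lambda\in K}$ be a weak$^*$-continuous family of type $\mathrm{III}_1$ factor states,
which are KMS at continuously varying inverse temperatures.
Then there are a $*$-homomorphism $\pi\colon A\to C_\sigma(K,\cR_\infty)$ and a norm-continuous family
of faithful normal states $\psi_\lambda$ on $\cR_\infty$ such that $\pi_\lambda(A)''=\cR_\infty$
and $\p_\lambda=\psi_\lambda\circ\pi_\lambda$.
\end{cor}

The Powers factors behave differently from both $\cR$ and $\cR_\infty$.

\begin{cor}\label{cor:powers}
Let $P$ be the injective factor of type $\mathrm{III}_q$, $0<q<1$. If $K$ has finite covering dimension,
the locally trivial bundles over $K$ with fiber $P$ are classified by $\check{H}^2(K;\IZ)$.
There is a bundle over $[0,1]$ with all fibers isomorphic to $P$ which is not locally trivial.
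\end{cor}

Locally trivial bundles are governed by the homotopy type of the automorphism group of the fiber;
see Evington--Pennig (\cite{ep}) for the tracial case. Thus the locally trivial cases of these
corollaries can also be approached through Ozawa's theorem (\cite{ozawa:aut}, extending \cite{pt})
that the approximately inner automorphisms of a strongly stable factor form a contractible group.
That theorem does not provide local trivializations, and Corollary~\ref{cor:powers} shows they need not exist.
The first bundle with a fixed factor as its fiber which is not locally trivial is due to
Mommaerts (\cite{mommaerts}), and has free group factors as fibers.

The dimension of $K$ is used only to produce central sequences. A bounded sequence $(a_n)_n$ in $M$ is
\emph{central} if $\|a_n\eta-\eta a_n\|_{\ru}\to0$ for every $\eta\in L^2(M)$. A bundle of factors has
\emph{property $\Gamma$} if it has a central sequence such that $0\le a_n\le1$ and
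$\p_\lambda(f(a_n))\to\int_0^1f$ uniformly in $\lambda$ for every $f\in C[0,1]$.
We say the modular group of $M$ is \emph{approximately inner} if there are self-adjoint $h_n\in M$ such that
\[
\|e^{ith_n}\eta e^{-ith_n}-\Delta^{it}\eta\|_{\ru}\to0
\]
for every $t\in\IR$ and $\eta\in L^2(M)$, where $\Delta_\lambda$ is the modular operator of $\p_\lambda$.
A \emph{Markov bundle} is the bundle given by a Bratteli diagram whose transition probabilities
are strictly positive continuous functions on $K$ (see Section~\ref{sec:range}).

\begin{thm}\label{thm:gamma}
Let $K$ be any compact metrizable space and $M$ be a continuous $\mathrm{W}^*$-bundle over $K$ whose fibers are
injective factors of type $\mathrm{III}$. The following are equivalent.
\begin{enumerate}[$(\rm i)$]
\item\label{con:gamma} $M$ has property $\Gamma$.
\item\label{con:markov} $M$ is isomorphic to a Markov bundle.
\item\label{con:inner} $M$ is isomorphic to a bundle whose modular group is approximately inner.
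\end{enumerate}
They hold if $K$ has finite covering dimension. For the bundles which satisfy them,
both assertions of Theorem~\ref{thm:main} hold without any assumption on the dimension of $K$.
\end{thm}

For example, take an infinite tensor product of locally trivial bundles of matrix algebras over $K$,
each equipped with a continuous field of faithful states. Its modular group is approximately inner,
however twisted the matrix bundles are. Hence it is trivial whenever its fibers are of type $\mathrm{III}_1$.
We do not know whether property $\Gamma$ is automatic for bundles of injective type $\mathrm{III}$ factors
over infinite-dimensional spaces. Nor do we address the corresponding question
of \cite{ozawa} for $\cR$, for which see \cite{ehsstw}.

The intertwining argument in Section~\ref{sec:class} is modeled on Lemma 14 and Theorem 15 in \cite{ozawa}.
There, nearby fibers are compared through the uniqueness of trace-preserving embeddings into $\cR^\omega$.
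We replace it with a semi-continuity statement for tuples of vectors (Lemma~\ref{lem:usc}),
which rests on the distance formula of \cite{hs}.
Section~\ref{sec:range} is a parametrized version of the description of flows by
matrix-valued random walks (\cite{cw,aeg}).

\section{Continuous $\mathrm{W}^*$-bundles}\label{sec:bundle}

We refer to \cite{haagerup:std} for the standard form. The right action is $\eta y=Jy^*J\eta$, and
the positive cone $L^2(P)_+$ is the closure of $\{x\xi x^*:x\in P\}$. The vectors
$\xi_\omega\in L^2(P)_+$ which represent $\omega\in P_*^+$ satisfy the Powers--St{\o}rmer inequality
$\|\xi_\omega-\xi_\rho\|^2\le\|\omega-\rho\|$. An inner automorphism is implemented by $\eta\mapsto u\eta u^*$.
If $U_{\alpha_n}$ converges strongly to a unitary operator, then the limit is of the form $U_\alpha$.

We will use the following consequence of partition of unity several times.
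\begin{enumerate}[$(\dagger)$]
\item[$(\dagger)$] In a module of sections over $K$ whose norm functions are upper semi-continuous,
a submodule which is dense in every fiber is dense.
\end{enumerate}

\begin{lem}\label{lem:basic}
Let $C(K)\subset M_0\subset\prod M_\lambda$ be a $*$-algebra which satisfies $(1)$ and $(2)$,
and $H$ be the closure of $M_0\xi$. Then $H$ is a $J$-invariant continuous field of Hilbert spaces
with fibers $L^2(M_\lambda)$, and
\[
M:=\{x\in\textstyle\prod M_\lambda: x\xi,\,x^*\xi\in H\}
=\{x\in\prod M_\lambda: xH\subset H,\ x^*H\subset H\}
\]
satisfies $(1)$--$(3)$ with $L^2(M)=H$. If $M_0$ is itself a continuous $\mathrm{W}^*$-bundle, then $M=M_0$.
The evaluation map $M\to M_\lambda$ is onto for every $\lambda$.
\end{lem}
\begin{proof}
By $(2)$, inner products are continuous on the closed span of $M_0\xi M_0$, which is a $J$-invariant
$M_0$-bimodule. By $(\dagger)$, both $M_0\xi$ and $\xi M_0$ are dense in it. This proves the assertion on $H$.
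(Recall that every vector in a fiber of a continuous field lies on a continuous section.)
If $x$ is bounded and $x\xi\in H$, then $x\xi M_0\subset H$ and so $xH\subset H$.
Hence the two descriptions of $M$ agree. It follows that $M$ is a $\mathrm{C}^*$-algebra and that
$H$ is an $M$-bimodule, from which $(1)$--$(3)$ are clear.

Assume $M_0$ is a bundle, and let $x\in M$ be a contraction. By Kaplansky's density theorem,
for each $\lambda$ there is a contraction $c\in M_0$ such that
$\|(c-x)\xi\|_\mu+\|(c-x)^*\xi\|_\mu<\e$ at $\mu=\lambda$, and hence near $\lambda$.
Partition of unity and $(3)$ yield $x\in M_0$.

Finally, let $y\in M_\lambda$ be a self-adjoint contraction. Take self-adjoint contractions $c_n\in M$
with $\|(c_{n,\lambda}-y)\xi_\lambda\|<2^{-n}$. Put $x_1=c_1$ and $x_{n+1}=(1-f_n)x_n+f_nc_{n+1}$, where
$f_n\in C(K,[0,1])$ equals $1$ at $\lambda$ and is supported on the open set
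$\{\mu:\|(c_{n+1}-x_n)\xi\|_\mu<2^{1-n}\}$. Then $(x_n)_n$ converges by $(3)$ to a lift of $y$.
\end{proof}

Since the unitary elements in $M_\lambda$ are exponentials, they lift to unitary elements in $M$.
The restriction of a bundle to a closed subset of $K$ is defined by applying Lemma~\ref{lem:basic}
to the restricted sections. For the KMS states in Corollary~\ref{cor:one},
we apply it to the $*$-algebra generated by $C(K)$ and $A$ in $\prod\pi_{\p_\lambda}(A)''$.
Condition $(2)$ holds, because
$\langle x\xi_\lambda y,\xi_\lambda\rangle=\p_\lambda(x\sigma_{i\beta(\lambda)/2}(y))$
for $x\in A$ and entire $y\in A$, where $\sigma$ is the flow and $\beta(\lambda)$ is the inverse temperature.

\section{Central sequences and the modular group}\label{sec:central}

In this section, the fibers of $M$ are factors. The central sequences form a $\mathrm{C}^*$-algebra
which contains $C(K)$. Let $(c_n)_n$ be any bounded sequence in $M$, and let $\lambda_n\to\lambda$.
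For a free ultrafilter $\cU$, the formula
\[
\langle C\eta_\lambda,\zeta_\lambda\rangle={\lim}_{\cU}\langle c_n\eta,\zeta\rangle_{\lambda_n},
\qquad\eta,\zeta\in L^2(M),
\]
defines a bounded operator $C$ on $L^2(M_\lambda)$. It commutes with the right action, and so $C\in M_\lambda$.
We call it a \emph{limit operator} of $(c_n)_n$.

\begin{lem}\label{lem:scalar}
Let $(c_n)_n$ be a central sequence and $\eta,\zeta\in L^2(M)$. Then
$\langle c_n\eta,\zeta\rangle-\p(c_n)\langle\eta,\zeta\rangle\to0$ uniformly on $K$.
\end{lem}
\begin{proof}
A limit operator $C$ of a central sequence is also given by
${\lim}_{\cU}\langle\eta c_n,\zeta\rangle_{\lambda_n}$, and so commutes with the left action.
Hence it is the scalar $\langle C\xi_\lambda,\xi_\lambda\rangle={\lim}_{\cU}\p_{\lambda_n}(c_n)$.
Since this applies to all subsequences, the assertion follows by compactness of $K$.
\end{proof}

In particular, property $\Gamma$ is invariant under isomorphisms.

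\begin{lem}\label{lem:partition}
Assume $M$ has property $\Gamma$, and let $g_1,\ldots,g_r\in C(K)$ be a partition of unity.
Then there are central sequences $(p_{j,n})_n$ of positive elements such that $\sum_jp_{j,n}=1$ and
$\|(p_{j,n}p_{k,n}-\delta_{j,k}p_{j,n})\eta\|_{\ru}\to0$ for every $\eta\in L^2(M)$, and such that
\begin{equation}\label{eq:convex}
\|\sum_jp_{j,n}\eta_j\|_\lambda^2\to\sum_jg_j(\lambda)\|\eta_j\|_\lambda^2
\end{equation}
uniformly in $\lambda$ for every $\eta_1,\ldots,\eta_r\in L^2(M)$.
\end{lem}
\begin{proof}
For $t,x\in[0,1]$, let $\chi_l(t,x)=\min\{1,((l+1)t-lx)_+\}$. This function increases from $0$ to $1$
as $t$ does, and $\chi_l(t,\,\cdot\,)$ agrees with the characteristic function of $[0,t]$ outside an interval
of length $1/l$. Let $(a_n)_n$ witness property $\Gamma$, and put $G_j=\sum_{i\le j}g_i$ and
\[
p_{j,n}=\chi_l(G_j,a_n)-\chi_l(G_{j-1},a_n)\in\mathrm{C}^*(C(K),a_n).
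\]
For a fixed $l$, these are central sequences. Since $L^2(M)$ is separable, they remain central if we let
$l=l(n)$ tend to infinity slowly enough, and then $\p(p_{j,n})\to g_j$ and $\p(p_{j,n}-p_{j,n}^2)\to0$
uniformly. As $0\le p_{j,n}p_{k,n}\le p_{j,n}-p_{j,n}^2$ for $j\ne k$, both assertions follow
from Lemma~\ref{lem:scalar}.
\end{proof}

To verify property $\Gamma$, we apply to a self-adjoint element its own distribution function.
For self-adjoint $h$, we denote by $\ad h$ the self-adjoint operator $\eta\mapsto h\eta-\eta h$.

\begin{lem}\label{lem:quantile}
Let $h_n\in M$ be self-adjoint elements such that
\[
\e_n:=\sup_\lambda\int_{-1}^1|\p_\lambda(e^{ith_n})|\,dt\to0
\ \mbox{ and }\
\|\min\{1,\e_n|\ad h_n|\}\eta\|_{\ru}\to0
\]
for all $\eta$ in a dense subset of $L^2(M)$. Then $M$ has property $\Gamma$.
\end{lem}
\begin{proof}
Let $X$ be a random variable which has the distribution of $h_n$ in the state $\p_\lambda$,
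and $Y$ be an independent one whose characteristic function is $(1-|t|)_+$.
The distribution function $H_{n,\lambda}(x)$ of $X+Y$ is jointly continuous in $(\lambda,x)$,
and is $\e_n$-Lipschitz in $x$ by Fourier inversion. Hence $a_{n,\lambda}=H_{n,\lambda}(h_{n,\lambda})$
defines a positive contraction $a_n\in\mathrm{C}^*(C(K),h_n)$.
The variable $H_{n,\lambda}(X+Y)$ is uniformly distributed on $[0,1]$, and it differs from
$H_{n,\lambda}(X)$ by at most $\e_n|Y|$. Thus the distribution of $a_{n,\lambda}$ tends to the
Lebesgue measure, uniformly in $\lambda$. Finally, the joint functional calculus for the left and right actions
of $h_n$ gives $\|a_n\eta-\eta a_n\|_\lambda\le\|\min\{1,\e_n|\ad h_n|\}\eta\|_\lambda$.
\end{proof}

The next lemma is where type $\mathrm{III}$ helps. It does not need injectivity.

\begin{lem}\label{lem:modular}
If the fibers of $M$ are type $\mathrm{III}$ factors and the modular group is
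approximately inner, then $M$ has property $\Gamma$.
\end{lem}
\begin{proof}
Let $(h_n)_n$ witness approximate innerness. Then $\Delta^{it}$ leaves $L^2(M)$ invariant, and so
the modular group $\sigma_t$ leaves $M$ invariant by Lemma~\ref{lem:basic}.
It suffices to check the two conditions of Lemma~\ref{lem:quantile} along a subsequence and
at points $\lambda_n\to\lambda$.

Fix $t$ and put $u_n=e^{ith_n}$. Since $u_n\eta-(\Delta^{it}\eta)u_n\to0$ for all $\eta\in L^2(M)$, one has
$u_nx\eta-\sigma_t(x)u_n\eta\to0$ for $x\in M$. Thus every limit operator $C$ of $(u_n)_n$ satisfies
$Cx=\sigma_t(x)C$ on $M_\lambda$, and hence $C=0$ unless $\sigma_t$ is inner on $M_\lambda$.
The set of those $t$ for which it is inner is a Borel subgroup of $\IR$, which is proper because $M_\lambda$ is
of type $\mathrm{III}$ and has separable predual (\cite{connes:thesis}). Hence it is Lebesgue null.
Therefore $\p_{\lambda_n}(e^{ith_n})\to0$ for almost every $t$, and $\e_n\to0$ by dominated convergence.

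The spectral measure of $\ad h_n$ at the vector $\eta_{\lambda_n}$ has Fourier transform
$\langle e^{ith_n}\eta e^{-ith_n},\eta\rangle_{\lambda_n}$, which converges pointwise to the continuous
function $\langle\Delta^{it}\eta,\eta\rangle_\lambda$. By L\'evy's continuity theorem, these measures
are tight. This implies the second condition.
\end{proof}

Recall that an injective factor $P$ which is not of type $\mathrm{I}$ satisfies $P\cong P\vt\cR$.
For tracial bundles, the following is contained in Corollary 12 in \cite{ozawa}, which goes back to \cite{kr,sato,tww}.

\begin{lem}\label{lem:findim}
If $K$ has finite covering dimension and $M_\lambda\cong M_\lambda\vt\cR$ for every $\lambda$,
then $M$ has property $\Gamma$.
\end{lem}
\begin{proof}
Let a finite subset $\cE\subset L^2(M)$ and $\e>0$ be given. We claim that for every norm-compact set
$\cC$ of self-adjoint elements in $M$, there are a finite open cover $\{V\}$ of $K$ and
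self-adjoint contractions $s_V\in M$ such that
\[
\|s_V\eta-\eta s_V\|_\mu<\e
\ \mbox{ and }\
|\p_\mu(e^{i(h+ts_V)})-\p_\mu(e^{ih})\cos t|<\e
\]
for $\mu\in V$, $\eta\in\cE$, $h\in\cC$, and $|t|\le1$. Indeed, $M_\lambda\cong M_\lambda\vt\cR$ has a
weakly null sequence of self-adjoint unitary elements $s_n$ which asymptotically commute with
every vector in $L^2(M_\lambda)$. By power series expansion,
$e^{i(h+ts_n)}\xi_\lambda-e^{ih}\xi_\lambda e^{its_n}\to0$, and $e^{its_n}\to\cos t$ weakly.
Since the expressions involved are Lipschitz in $(h,t)$, a lift of $s_n$ for large $n$
satisfies the inequalities on a neighborhood of $\lambda$. This proves the claim.

Let $d=\dim K$ and $m\geq1$. We use the claim successively for $l=1,\ldots,m(d+1)$. At the $l$-th step,
$\cC$ is the set of the linear combinations, with coefficients in $[-1,1]$, of all the elements $s_V$
chosen at the earlier steps. Afterwards, we take a finite common refinement $\cO_0\cup\cdots\cup\cO_d$ of these covers
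such that each $\cO_c$ consists of disjoint open sets, and functions $f_O\in C(K,[0,1])$ supported in $O$
such that the sets $\{f_O=1\}$ cover $K$. Let $c(l)$ be the residue of $l$ modulo $d+1$, and
$V(l,O)$ be a member of the $l$-th cover which contains $O$. Put
\[
h=\sum_l\sum_{O\in\cO_{c(l)}}f_Os_{V(l,O)}.
\]
At each point $\mu$, every $l$ contributes at most one non-zero term, and at least $m$ of the terms
have coefficient $1$. Adding the terms one at a time, we obtain
\[
|\p_\mu(e^{ith})|\le(\cos t)^m+m(d+1)\e
\ \mbox{ and }\
\|h\eta-\eta h\|_\mu\le m(d+1)\e
\]
for $|t|\le1$ and $\eta\in\cE$. Take $\e=m^{-2}$ and let $\cE$ consist of the first $m$ terms of a dense sequence.
Then Lemma~\ref{lem:quantile} applies to the resulting sequence.
\end{proof}

\section{The flow of weights and classification}\label{sec:class}

Let $\tau$ be the canonical trace on $\widetilde{P}$, with $\tau\circ\theta_s=e^{-s}\tau$.
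For $\omega\in P_*^+$, let $k_\omega$ be the density of its dual weight with respect to $\tau$.
The functional $\hat\omega$ is defined by
\[
\hat\omega(z)=\tau(z\,1_{(1,\infty)}(k_\omega)),\qquad z\in\cZ(\widetilde{P}).
\]
It satisfies $\hat\omega(1)=\omega(1)$ and $\widehat{e^s\omega}=e^sT_s\hat\omega$, and is additive on
functionals with orthogonal supports. The functionals $\hat\omega$ span a dense subspace of $F(P)$,
and the main theorem of Haagerup and St{\o}rmer (\cite{hs}) states that
\begin{equation}\label{eq:hs}
\inf_{u\in\cU(P)}\|u\omega u^*-\rho\|=\|\hat\omega-\hat\rho\|
\end{equation}
for every $\omega,\rho\in P_*^+$. Here $\cU(P)$ is the unitary group.

\begin{lem}\label{lem:flow}
If the fibers of $M$ are factors, then $\cF(M)$ is a bundle of flows.
\end{lem}
\begin{proof}
Everything except for the semi-continuity of the norm follows at once from the facts recalled above.
We first show that $\mu\mapsto\|\omega_\eta-\omega_\zeta\|_\mu$ is upper semi-continuous at $\lambda$,
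for $\eta,\zeta\in L^2(M)$. By the Jordan decomposition, there are $a,b\in L^2(M)$ such that
$\omega_\eta-\omega_\zeta=\omega_a-\omega_b$ and $\|\omega_\eta-\omega_\zeta\|=\|a\|^2+\|b\|^2$ at $\lambda$.
The rows $X=(\eta,b)$ and $Y=(\zeta,a)$ define the same functional on $M_\lambda$. Hence
$X_\lambda=(Yv)_\lambda$ for a contraction $v\in\IM_2(M)$. Since $\omega_{Yv}\le\omega_Y$, one has
\[
\|\omega_X-\omega_Y\|_\mu\le\|\omega_X-\omega_{Yv}\|_\mu+\|Y\|_\mu^2-\|Yv\|_\mu^2\to0
\]
as $\mu\to\lambda$. It follows that $\limsup_{\mu\to\lambda}\|\omega_\eta-\omega_\zeta\|_\mu\le\|a\|_\lambda^2+\|b\|_\lambda^2$.

By \eqref{eq:hs}, the function
$\|\hat\omega_\eta-\hat\omega_\zeta\|_\mu=\inf_{u\in\cU(M)}\|\omega_{u\eta}-\omega_\zeta\|_\mu$
is upper semi-continuous, too. We apply this to $\diag(\eta_1,\ldots,\eta_n)$ and
$\diag(\zeta_1,\ldots,\zeta_n)$ in the bundle $\IM_n(M)$, which has the same flows as $M$.
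This proves the assertion for $\sum\hat\omega_{\eta_i}-\sum\hat\omega_{\zeta_i}$, and hence for
all rational linear combinations of the generators. Every element of $\cF(M)$ is locally uniformly
approximated by these.
\end{proof}

An isomorphism $\alpha\colon P\to Q$ induces a conjugacy of the flows of weights, and the
corresponding map $\alpha_*\colon F(P)\to F(Q)$ is determined by
$\alpha_*\hat\omega_\eta=\hat\omega_{U_\alpha\eta}$. Thus an isomorphism of bundles induces an isomorphism
of their bundles of flows. We use the following known results on a single injective factor $P$.
\begin{enumerate}[$(\rm A)$]
\item If $P$ and $Q$ are injective factors of type $\mathrm{III}$, then every conjugacy of their
flows of weights is induced by an isomorphism (\cite{connes,krieger,haagerup,st}).
\item An automorphism $\alpha$ of $P$ with $\alpha_*=\mathrm{id}$ is approximately inner
(Theorem 1 in \cite{kst}, and \cite{connes} for type $\mathrm{II}$).
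\item $P$ is the von Neumann algebra of a non-singular equivalence relation which is
an increasing union of relations with finite classes (\cite{connes,krieger,haagerup}).
\end{enumerate}
Tuples of vectors are given the $\ell_2$-norm, and operators act on them entrywise.

\begin{lem}\label{lem:single}
Let $P$ be an injective factor which is not of type $\mathrm{I}$, and $\eta\in L^2(P)^m$.
\begin{enumerate}[$(\rm i)$]
\item For every $\e>0$, there are a finite-dimensional unital $*$-subalgebra $D\subset P$,
a vector $X\in L^2(P)_+$ which commutes with $D$, and $x_1,\ldots,x_m\in D$ such that $\|\eta-(x_iX)_i\|<\e$.
\item For every contraction $v\in P$, one has
\[
\inf_{w\in\cU(P)}\|w\eta w^*-v\eta v^*\|\le2(\|\eta\|^2-\|v\eta v^*\|^2)^{1/2}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Ad $(\rm i)$. The finite subrelations in $(\rm C)$ give an increasing sequence of finite type $\mathrm{I}$
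subalgebras $P_n$ with dense union, and conditional expectations $E_n$ onto them which preserve
a common faithful normal state. The subspaces $L^2(P_n)\subset L^2(P)$, embedded by
$\xi_\omega\mapsto\xi_{\omega\circ E_n}$, have dense union. Take a large $n$ and
a faithful normal tracial state $\tau_n$ on $P_n$. The vector $X=\xi_{\tau_n\circ E_n}$ commutes with $P_n$,
and $P_nX$ is dense in $L^2(P_n)$. Since $P_n$ is hyperfinite, we find $D$ inside $P_n$.

Ad $(\rm ii)$. The unitary group is weakly dense in the unit ball of $P\cong P\vt\cR$. Indeed, a convex combination
$\sum t_ku_k$ of unitary elements in $P\otimes\IM_{2^n}$ is a weak limit of unitary elements
$\sum u_kp_k$, where $(p_k)_k$ is a partition of unity by projections of trace $t_k$ in a remote tail of
$\cR=\bigotimes\IM_2$. Now let $w\to v$ weakly. Then
\[
\|(w-v)\eta\|^2\to\|\eta\|^2-\|v\eta\|^2
\ \mbox{ and }\
\|\eta(w-v)^*\|^2\to\|\eta\|^2-\|\eta v^*\|^2,
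\]
and both limits are at most $\|\eta\|^2-\|v\eta v^*\|^2$.
\end{proof}

The main result of this section allows type $\mathrm{II}$ fibers, and so it includes
the triviality of bundles of $\cR$ with property $\Gamma$.

\begin{thm}\label{thm:lift}
Let $M$ and $N$ be continuous $\mathrm{W}^*$-bundles over $K$ with property $\Gamma$, whose fibers are
injective factors not of type $\mathrm{I}$. Let $\gamma\colon\cF(M)\to\cF(N)$ be an isomorphism such that
\[
\cI_\lambda=\{\alpha\colon M_\lambda\to N_\lambda\mbox{ isomorphism}:\alpha_*=\gamma_\lambda\}
\]
is non-empty for every $\lambda$. Then $\gamma$ is induced by an isomorphism from $M$ onto $N$.
\end{thm}

By $(\rm A)$, the sets $\cI_\lambda$ are automatically non-empty for type $\mathrm{III}$ fibers.
They are invariant under composition with inner automorphisms. In the rest of this section we keep the
setting of the theorem. For $\eta\in L^2(M)^m$ and $\zeta\in L^2(N)^m$, we define
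\[
d_\lambda(\eta,\zeta)=\inf_{\alpha\in\cI_\lambda}\|U_\alpha\eta_\lambda-\zeta_\lambda\|.
\]

\begin{lem}\label{lem:usc}
The function $\lambda\mapsto d_\lambda(\eta,\zeta)$ is upper semi-continuous.
\end{lem}
\begin{proof}
Fix $\lambda$ and $\alpha\in\cI_\lambda$. All limits below are taken as $\mu\to\lambda$.
Since $d_\mu$ is $1$-Lipschitz in $\eta_\mu$ and in $\zeta_\mu$, it suffices to prove $d_\mu(\eta,\zeta)\to0$
under the assumption $\zeta_\lambda=U_\alpha\eta_\lambda$. For the same reason and by Lemma~\ref{lem:single},
we may assume $\eta_\lambda=(x_iX_\lambda)_i$, where $x_i$ belong to a finite-dimensional unital $*$-subalgebra
$D\subset M_\lambda$, and $X\in L^2(M)$ is such that $X_\lambda$ is positive and commutes with $D$.

We first transport $D$ and $X_\lambda$ to the nearby fibers. By projectivity of the cone over $D$ (\cite{loring}),
the inclusion $D\subset M_\lambda$ lifts to a completely positive contractive order zero map $\rho\colon D\to M$.
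Put $h=\rho(1)$. By \cite{wz}, for each $\mu$ there is a $*$-homomorphism $\pi_\mu\colon D\to M_\mu$,
whose range commutes with $h_\mu$, such that $\rho(x)_\mu=h_\mu\pi_\mu(x)$. Since $h_\lambda=1$, one has
\[
(\pi_\mu(x)-\rho(x)_\mu)Z_\mu\to0\ \mbox{ and }\ Z_\mu(\pi_\mu(x)-\rho(x)_\mu)\to0
\]
for every $x\in D$ and $Z\in L^2(M)$. Let $X_\mu^+$ be the vector in $L^2(M_\mu)_+$ nearest to $X_\mu$.
Then $\|X_\mu^+-X_\mu\|\to0$, because $X_\lambda$ is approximated by values of the positive sections
$y\xi y^*$, $y\in M$. The vector
\[
Y_\mu=\int_{\cU(D)}\pi_\mu(u)X_\mu^+\pi_\mu(u)^*\,du
\]
is positive, commutes with $\pi_\mu(D)$, and satisfies $\pi_\mu(1)Y_\mu=Y_\mu$.
Since $\rho(u)X\rho(u)^*-X$ vanishes at $\lambda$ for every $u$, one has $\|Y_\mu-X_\mu\|\to0$, and hence
$\|(\pi_\mu(x_i)Y_\mu)_i-\eta_\mu\|\to0$. We carry out the same construction in $N$, for $\alpha|_D$ and
$U_\alpha X_\lambda$, and obtain $\rho'$, $X'$, $\pi'_\mu$, and $Y'_\mu$ with
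$\|(\pi'_\mu(x_i)Y'_\mu)_i-\zeta_\mu\|\to0$.

Let $\{e^a_{kl}\}$ be matrix units for $D$, where $a$ labels the simple summands. Consider the positive vectors
$Y^a_\mu=\pi_\mu(e^a_{11})Y_\mu$ and $Y'^a_\mu=\pi'_\mu(e^a_{11})Y'_\mu$. The section
\[
\gamma(\hat\omega_{\rho(e^a_{11})X})-\hat\omega_{\rho'(e^a_{11})X'}\in\cF(N)
\]
vanishes at $\lambda$, because $\alpha_*=\gamma_\lambda$. By Lemma~\ref{lem:flow}, it follows that
\[
\|\gamma_\mu(\hat\omega_{Y^a_\mu})-\hat\omega_{Y'^a_\mu}\|\to0.
\]
For each $\mu$, we identify $M_\mu$ with $N_\mu$ by an arbitrary element of $\cI_\mu$, so that
$\gamma_\mu$ becomes the identity. By \eqref{eq:hs} and the Powers--St{\o}rmer inequality, there are
$w^a_\mu\in\cU(N_\mu)$ such that $\|w^a_\mu Y^a_\mu(w^a_\mu)^*-Y'^a_\mu\|\to0$. The contraction
\[
v_\mu=\sum_{a,k}\pi'_\mu(e^a_{k1})w^a_\mu\pi_\mu(e^a_{1k})
\]
satisfies $v_\mu\pi_\mu(x)=\pi'_\mu(x)v_\mu$ for $x\in D$, and
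\[
v_\mu Y_\mu v_\mu^*-Y'_\mu
=\sum_{a,k}\pi'_\mu(e^a_{k1})\bigl(w^a_\mu Y^a_\mu(w^a_\mu)^*-Y'^a_\mu\bigr)\pi'_\mu(e^a_{1k})\to0.
\]
Therefore $\|v_\mu\eta_\mu v_\mu^*-\zeta_\mu\|\to0$. Since $\|\eta\|_\mu-\|\zeta\|_\mu\to0$,
Lemma~\ref{lem:single} allows us to replace $v_\mu$ with unitary elements. This proves $d_\mu(\eta,\zeta)\to0$.
\end{proof}

\begin{lem}\label{lem:extension}
Let $\eta\in L^2(M)^{m+1}$ and $\zeta\in L^2(N)^m$, and denote by $\eta^\circ$ the first $m$ entries of $\eta$.
Assume $d_\lambda(\eta^\circ,\zeta)<\e$ for all $\lambda$. Then, for every $\delta>0$, there is
$Z\in L^2(N)^{m+1}$ such that $\|Z^\circ-\zeta\|_{\ru}<\e$ and $d_\lambda(\eta,Z)<\delta$ for all $\lambda$.
\end{lem}
\begin{proof}
For each $\lambda$, take $\alpha\in\cI_\lambda$ with $\|U_\alpha\eta^\circ_\lambda-\zeta_\lambda\|<\e$,
and extend $U_\alpha\eta_\lambda$ to an element of $L^2(N)^{m+1}$. By Lemma~\ref{lem:usc} and compactness,
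we obtain $Z_1,\ldots,Z_r\in L^2(N)^{m+1}$ and a partition of unity $g_1,\ldots,g_r$ such that
\[
d_\lambda(\eta,Z_j)<\delta/4\ \mbox{ and }\ \|Z_j^\circ-\zeta\|_\lambda<\e
\]
whenever $g_j(\lambda)>0$. Take $p_{j,n}\in N$ as in Lemma~\ref{lem:partition} and put
$Z(n)=\sum_jp_{j,n}Z_j$. By \eqref{eq:convex}, one has $\|Z(n)^\circ-\zeta\|_{\ru}<\e$ for large $n$.
We claim that the other inequality also holds for large $n$.

If not, then after passing to a subsequence there are $\lambda_n\to\lambda$ such that
$d_{\lambda_n}(\eta,Z(n))\geq\delta$. We may assume $g_1(\lambda)>0$. By $(\rm B)$, any two elements of
$\cI_\lambda$ differ by an approximately inner automorphism. Hence, for each $j$ with $g_j(\lambda)>0$, there
is $u_j\in\cU(N)$ such that $\|u_jZ_1u_j^*-Z_j\|_\lambda<\delta/2$. Put $u_j=1$ for the other $j$, and
consider the contractions $v_n=\sum_jp_{j,n}^{1/2}u_jp_{j,n}^{1/2}$. By centrality and
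Lemma~\ref{lem:partition}, up to errors which tend to zero uniformly on $K$,
\[
v_nZ_1v_n^*\approx\sum_{j,k}p_{j,n}p_{k,n}u_jZ_1u_k^*\approx\sum_jp_{j,n}u_jZ_1u_j^*.
\]
Thus \eqref{eq:convex} implies $\|v_nZ_1v_n^*\|_{\lambda_n}\to\|Z_1\|_\lambda$ and
\[
\lim_n\|v_nZ_1v_n^*-Z(n)\|_{\lambda_n}^2=\sum_jg_j(\lambda)\|u_jZ_1u_j^*-Z_j\|_\lambda^2<\delta^2/4.
\]
By Lemma~\ref{lem:single}, for large $n$ there is $w_n\in\cU(N_{\lambda_n})$ such that
$\|w_nZ_1w_n^*-Z(n)\|_{\lambda_n}<\delta/2$. Since $g_1(\lambda_n)>0$ eventually, we obtain
$d_{\lambda_n}(\eta,Z(n))<\delta/4+\delta/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Lemma~\ref{lem:extension} also holds with the roles of $M$ and $N$ exchanged. Fix a sequence in $L^2(M)$ and one
in $L^2(N)$, all of whose tails are dense. Starting from the empty tuples, we construct
$\eta(n)\in L^2(M)^n$ and $\zeta(n)\in L^2(N)^n$ such that $d_\lambda(\eta(n),\zeta(n))<2^{-n}$ for all $\lambda$.
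If $n$ is even, we obtain $\eta(n+1)$ by appending to $\eta(n)$ the next term of the sequence in $L^2(M)$, and
Lemma~\ref{lem:extension} provides $\zeta(n+1)$ with $\|\zeta(n+1)^\circ-\zeta(n)\|_{\ru}<2^{-n}$.
If $n$ is odd, we do the same on the other side.

The $i$-th entries converge, as $n\to\infty$, to $\eta_i\in L^2(M)$ and $\zeta_i\in L^2(N)$, and they move by at most
$2^{1-i}$ after they are introduced. Hence $\{\eta_i\}$ is dense in $L^2(M)$ and $\{\zeta_i\}$ is dense in $L^2(N)$.
Fix $\lambda$ and take $\alpha_n\in\cI_\lambda$ such that $\|U_{\alpha_n}\eta(n)_\lambda-\zeta(n)_\lambda\|<2^{-n}$.
Then $U_{\alpha_n}\eta_{i,\lambda}\to\zeta_{i,\lambda}$ for every $i$. Thus $U_{\alpha_n}$ converges strongly
to an isometry with dense range, which is therefore $U_{\alpha_\lambda}$ for an isomorphism
$\alpha_\lambda\colon M_\lambda\to N_\lambda$. Since $\hat\omega_\eta$ depends continuously on $\eta$, one has
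$\alpha_\lambda\in\cI_\lambda$. The family $(U_{\alpha_\lambda})_\lambda$ sends $\eta_i$ to $\zeta_i$, and so
it maps $L^2(M)$ onto $L^2(N)$.
\end{proof}

\section{Markov bundles and the range of the invariant}\label{sec:range}

Consider a Bratteli diagram with finite vertex sets $I_0=\{*\},I_1,I_2,\ldots$, and write $s(e)$ and $r(e)$ for
the source and range of an edge. Let $D_n$ be the associated finite-dimensional algebra, with matrix units $e_{a,b}$
indexed by the pairs of paths from $*$ to a common vertex in $I_n$. Let $p_e\in C(K)$ be strictly positive
functions such that $\sum_{s(e)=i}p_e=1$ for every vertex $i$, and let $p_a$ be their product along a path $a$.
The densities $\rho_n=\sum_ap_ae_{a,a}\in C(K)\otimes D_n$ define a state $\p_\lambda$ on $\bigcup D_n$. It is
faithful on the von Neumann algebra $M_\lambda$ generated in its GNS representation, and its modular group
is implemented on $D_n$ by $\rho_n^{it}$. Since
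$\langle x\xi y,\xi\rangle=\Tr(x\rho_n^{1/2}y\rho_n^{1/2})$ for $x,y\in C(K)\otimes D_n$,
Lemma~\ref{lem:basic} applies to $\bigcup C(K)\otimes D_n$. The resulting bundle $M$ is what we call
a \emph{Markov bundle}. Its fibers are injective, and $h_n=\log\rho_n$ shows that its modular group is approximately inner.

We recall the computation of its flows (cf.\ \cite{cw}). Identify $F(\IC)$ with the real space $L^1(\IR)$
in such a way that $(T_sg)(t)=g(t-s)$. Then $F(D_n)=L^1(\IR)^{I_n}$. The $\p_\lambda$-preserving conditional
expectations onto $D_n$ extend to trace-preserving ones between the cores, and these map centers into centers.
By martingale convergence, $\cZ(\widetilde{M}_\lambda)$ is the space of the bounded martingales
$(z_n)_n$ with $z_n\in\cZ(\widetilde{D}_n)$. Hence $F(M_\lambda)$ is the Banach space inductive limit of
the spaces $F(D_n)$. The connecting maps $\Pi_n^\lambda$ and the canonical maps
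$\iota_n^\lambda\colon F(D_n)\to F(M_\lambda)$ commute with $T_s$ and send $\hat\omega$ to $\widehat{\omega\circ E}$,
where $E$ is the relevant expectation. If $\omega$ has density $e_{a,a}$ in $D_n$, then $\omega\circ E$
has density $\sum_ep_e(\lambda)e_{ae,ae}$ in $D_{n+1}$. Since the translates of these $\hat\omega$ span a dense subspace,
we find
\begin{equation}\label{eq:connect}
(\Pi_n^\lambda g)_j=\sum_{r(e)=j}p_e(\lambda)\,T_{\log p_e(\lambda)}\,g_{s(e)}.
\end{equation}

\begin{thm}\label{thm:range}
Every bundle of flows $\cF$ over $K$ is isomorphic to $\cF(M)$ for a Markov bundle $M$ whose fibers are factors.
\end{thm}

For a finite measure $m$ on $\IR$ (or an integrable function), we write $m*f=\int T_tf\,dm(t)$.
We begin with a lemma on a single flow, whose predual is $F=L^1(\Omega)$.

\begin{lem}\label{lem:walk}
Let $(v_i)_{i\in I}$ be finitely many states in $F$, let $G\subset L^1(\IR)^I$ be a finite subset, and $\e>0$.
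Then there are finitely many states $w_j\in F$ and finitely supported positive measures $m_{ij}$ on $\IR$ such that
$\sum_jm_{ij}(\IR)=1$ and
\[
\|v_i-\sum_jm_{ij}*w_j\|<\e,\qquad
\sum_j\|\sum_im_{ij}*g_i\|_1<\|\sum_ig_i*v_i\|+\e
\]
for all $i\in I$ and $g\in G$.
\end{lem}
\begin{proof}
Let $\IR$ act on $L^1(\IR,F)=L^1(\IR\times\Omega)$ by translation. The contraction
$Qu=\int T_tu(t)\,dt$ from this space into $F$ satisfies $Q(k\otimes w)=k*w$. For $R>0$, the formula
$(\Psi v)(t)=R^{-1}1_{[0,R]}(t)T_{-t}v$ defines a positive isometry such that $Q\Psi=\mathrm{id}$ and
$\|\Psi T_s-T_s\Psi\|\le2|s|/R$. Thus, for large $R$,
\[
\|\sum_ig_i*\Psi v_i\|<\|\sum_ig_i*v_i\|+\e\quad\mbox{for }g\in G.
\]
Averaging over a fine finite partition of $\Omega$, we approximate $\Psi v_i$ by $\sum_jk_{ij}\otimes w_j$,
where $w_j$ are disjointly supported states, $k_{ij}\geq0$, and $\sum_j\int k_{ij}=1$.
Since $\|\sum_jk_j\otimes w_j\|=\sum_j\|k_j\|_1$ for any $k_j$, the measures $k_{ij}\,dt$ satisfy both inequalities.
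They persist if we replace $k_{ij}\,dt$ with a weakly close finitely supported positive measure of the same mass.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
We call $v\in\cF$ a \emph{field of states} if every $v_\lambda$ belongs to the set $S_\lambda$ of states in $F_\lambda$.
We first observe that the values at $\lambda$ of the fields of states are dense in $S_\lambda$. For $f\in\cF$, the function
\[
\dist(f_\mu,S_\mu)=\max\{\|f_\mu\|-1,\,1-f_\mu(1)\}
\]
is upper semi-continuous in $\mu$ and convex in $f$. Let $\delta(f)$ be its maximum over $K$. By (a) and
partition of unity, there is $f$ with $\delta(f)<\e$ whose value at $\lambda$ is within $\e$ of a given state.
In the same way, whenever $\delta(f)<\e$, there is $f'$ with $\delta(f')<\e/2$ and $\|f-f'\|_{\ru}<\e$.
By iteration we find a field of states within $2\e$ of $f$, as desired. We fix a dense sequence $(y_k)_k$ in the
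set of the fields of states, and a metric on $K$.

We construct the diagram level by level, together with fields of states $(v^n_i)_{i\in I_n}$, starting from
$v^0_*=y_1$. These define positive contractions
\[
\Phi_n^\lambda\colon L^1(\IR)^{I_n}\ni g\mapsto\sum_ig_i*v^n_{i,\lambda}\in F_\lambda,
\]
which commute with $T_s$ and preserve the total mass. If $G\colon K\to L^1(\IR)^{I_n}$ is continuous, then the section
$\Phi_nG\colon\lambda\mapsto\Phi_n^\lambda(G_\lambda)$ belongs to $\cF$. Write
$\Pi^\lambda_{k,n}=\Pi^\lambda_{n-1}\cdots\Pi^\lambda_k$. As soon as $I_k$ is defined, we fix a dense sequence in
$L^1(\IR)^{I_k}$. Let $\cG_n$ be the finite set of the continuous functions $\lambda\mapsto\Pi^\lambda_{k,n}g$,
where $k\le n$ and $g$ is one of the first $n$ terms of the $k$-th sequence. We will arrange that
\begin{align}
&\|v^n_i-\sum_{s(e)=i}p_eT_{\log p_e}v^{n+1}_{r(e)}\|_{\ru}\le2^{-n}\quad\mbox{for }i\in I_n,\label{eq:a}\\
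&\|\Pi_n^\mu G_\mu\|\le\sup_{\dist(\lambda,\mu)<2^{-n}}\|\Phi_nG\|_\lambda+2^{-n}
\quad\mbox{for }G\in\cG_n,\ \mu\in K,\label{eq:b}
\end{align}
and that a translate of each of $y_1,\ldots,y_n$ occurs among the $v^{n+1}_j$.

Suppose the $n$-th level is constructed, and put $\e=2^{-n-1}$. For each $\lambda$, we apply Lemma~\ref{lem:walk}
to $(v^n_{i,\lambda})_i$ and $\{G_\lambda:G\in\cG_n\}$. We may assume that the resulting $w_j$ are values of
fields of states, which we denote by the same letters. By (c) and continuity of $G$, one has
\[
\|v^n_i-\sum_jm_{ij}*w_j\|_\mu<\e
\ \mbox{ and }\
\sum_j\|\sum_im_{ij}*G_{\mu,i}\|_1<\|\Phi_nG\|_\lambda+\e
\]
for all $\mu$ in a neighborhood of $\lambda$ of diameter less than $2^{-n}$. Take a finite subcover and a
partition of unity $(\chi_l)_l$ subordinated to it. Let $I_{n+1}$ be the disjoint union of the
corresponding sets of indices $j$, and multiply the measures $m_{ij}$ which come from the $l$-th neighborhood
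by $\chi_l(\mu)$. We also add to $I_{n+1}$ new indices with $w_j=y_1,\ldots,y_n$ and $m_{ij}=0$.
The result can be written as
\[
m_{ij}^\mu=\sum_{s(e)=i,\,r(e)=j}q_e(\mu)\delta_{t_e},
\]
with finitely many edges $e$, constants $t_e\in\IR$, and $q_e\in C(K)_+$ such that $\sum_{s(e)=i}q_e=1$.
Allowing $q_e=0$, we may assume every $i$ is joined to every $j$. By convexity, \eqref{eq:a} and \eqref{eq:b}
hold with error $\e$, if we use $q_eT_{t_e}$ and $w_j$ in place of $p_eT_{\log p_e}$ and $v^{n+1}_j$.

It remains to make the labels $t_e$ the logarithms of the weights. For a large number $L$, put $c_e=\exp(t_e-L)$,
and replace $e$ with $\lceil1/c_e\rceil$ parallel edges of weights
\[
\min\{c_e,(q_e-(k-1)c_e)_+\},\qquad k=1,\ldots,\lceil1/c_e\rceil.
\]
These are continuous functions whose sum is $q_e$, and at each point all but at most one of them equal $0$ or $c_e$.
Hence the measure $\sum p\,\delta_{L+\log p}$, where $p$ runs over the non-zero new weights, is within $2c_e$ of
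$q_e\delta_{t_e}$ in total variation. Thus, for $L$ large and $v^{n+1}_j=T_Lw_j$, both inequalities hold with error at most $3\e/2$.
Finally, we make the weights strictly positive by mixing them with a small multiple of the uniform distribution
on the edges leaving each vertex. The additional error is uniformly small, because $(p,f)\mapsto pT_{\log p}f$
is continuous for $p\in[0,1]$ and $f$ in $\cF$ or $L^1(\IR)$. This completes the construction.

Let $M$ be the resulting Markov bundle. By \eqref{eq:connect} and \eqref{eq:a}, one has
$\|\Phi_{n+1}^\lambda\Pi_n^\lambda-\Phi_n^\lambda\|\le2^{-n}$. Hence
\[
\gamma_\lambda(\iota_k^\lambda g)=\lim_n\Phi_n^\lambda\Pi^\lambda_{k,n}g
\]
defines a positive contraction $\gamma_\lambda\colon F(M_\lambda)\to F_\lambda$, which commutes with $T_s$ and
preserves the total mass. The convergence is uniform in $\lambda$, and so the section
$f\colon\lambda\mapsto\gamma_\lambda(\iota_k^\lambda g)$ belongs to $\cF$. If $g$ is a term of the fixed dense sequence,
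then \eqref{eq:b} and (c) imply
\[
\|\iota_k^\mu g\|=\lim_n\|\Pi^\mu_{k,n+1}g\|\le\lim_n\sup_{\dist(\lambda,\mu)<2^{-n}}\|f_\lambda\|=\|f_\mu\|.
\]
Thus $\gamma_\mu$ is isometric. For $n>k$, the state $y_{k,\mu}$ lies in the closure of the image of the unit ball
under $\Phi_n^\mu$, and $\|\gamma_\mu\iota_n^\mu-\Phi_n^\mu\|\le2^{1-n}$. Hence $\gamma_\mu$ is onto.
Its adjoint is a unital surjective isometry between the self-adjoint parts of abelian von Neumann algebras,
and so $\gamma_\mu$ is induced by a conjugacy of flows. In particular, the flow of $M_\mu$ is ergodic and
$M_\mu$ is a factor.

If $\eta=x\xi$ with $x\in C(K)\otimes D_k$, then $\omega_\eta$ is the composite of the expectation onto $D_k$ and
a continuous family of positive functionals on $D_k$. So $\hat\omega_{\eta_\lambda}=\iota_k^\lambda(G_\lambda)$
for a continuous function $G$, and $\gamma(\hat\omega_\eta)\in\cF$. It follows that $\gamma$ maps $\cF(M)$
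isometrically into $\cF$, and it is onto by $(\dagger)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:gamma}]
A factor is of type $\mathrm{III}$ if and only if its flow of weights is not conjugate to the translation flow on $\IR$.
Hence, by Theorem~\ref{thm:range} and Lemma~\ref{lem:modular}, every conservative bundle of flows comes from
a Markov bundle of injective type $\mathrm{III}$ factors which has property $\Gamma$.
By Theorem~\ref{thm:lift} and $(\rm A)$, every isomorphism between the invariants of two bundles of injective
type $\mathrm{III}$ factors with property $\Gamma$ is induced by an isomorphism of the bundles.
This proves the classification of these bundles over an arbitrary $K$, as well as
$(\rm\ref{con:gamma})\Rightarrow(\rm\ref{con:markov})$.
We have already seen $(\rm\ref{con:markov})\Rightarrow(\rm\ref{con:inner})$, and
$(\rm\ref{con:inner})\Rightarrow(\rm\ref{con:gamma})$ is Lemma~\ref{lem:modular}.
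If $K$ has finite covering dimension, then $(\rm\ref{con:gamma})$ always holds by Lemma~\ref{lem:findim}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:one} and \ref{cor:powers}]
The invariant of $C_\sigma(K,P)$ is $C(K,F(P))$. If all fibers of $M$ are of type $\mathrm{III}_1$, then
$F(M_\lambda)=\IR$ and $\cF(M)=C(K,\IR)$. So Theorem~\ref{thm:main} gives an isomorphism
$\alpha\colon M\to C_\sigma(K,\cR_\infty)$. For the bundle of KMS states, whose fibers are injective by nuclearity,
we let $\pi$ be the composite of $A\to M$ and $\alpha$, and $\psi_\lambda=\p_\lambda\circ\alpha_\lambda^{-1}$.
This family is norm-continuous, because $\lambda\mapsto U_{\alpha_\lambda}\xi_\lambda$ is continuous.

Let now $P$ be as in Corollary~\ref{cor:powers}. Its flow is the rotation flow on $\IT=\IR/(\log q)\IZ$.
By Theorem~\ref{thm:main}, applied to closed neighborhoods, $M$ is locally trivial if and only if $\cF(M)$ is.
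The automorphisms of the flow are the rotations, and a family of rotations indexed by a compact set $L$ preserves
$C(L,L^1(\IT))$ if and only if it is continuous. Hence the locally trivial bundles of flows correspond to
the principal $\IT$-bundles, which are classified by $\check{H}^2(K;\IZ)$.
Finally, let $\nu\in L^1(\IT)$ be the invariant state, and $\cF$ consist of the functions
$f\colon[0,1]\to L^1(\IT)$ which are continuous on $(0,1]$ and satisfy
$\lim_{\lambda\searrow0}f_\lambda=f_0(1)\nu$. This is a conservative bundle of flows. If $f_0\neq0$ and $f_0(1)=0$,
then $\|f_\lambda\|$ is discontinuous at $0$. Thus $\cF$, and hence the corresponding bundle with fibers $P$,
is not trivial on any neighborhood of $0$.
\end{proof}

\end{document}
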